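\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Solutions of scalar field equations with no symmetry in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finite energy solutions of $-\Delta u=g(u)$ in $\R^N$ by placing bumps along a balanced graph, following the method that Breiner and Kapouleas used for constant mean curvature surfaces. For every $N\ge2$ and every odd $C^{1,\alpha}$ nonlinearity of Berestycki--Lions type we obtain infinitely many solutions with trivial symmetry group. No uniqueness or nondegeneracy of the ground state is assumed. This settles the existence of solutions without symmetry in dimensions $N\ge3$. For these nonlinearities it also settles the Berestycki--Lions problem on nonradial solutions in the remaining dimensions two and three.
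\end{abstract}

\maketitle

\section{Introduction}

Standing waves of nonlinear Schr\"odinger and Klein--Gordon equations solve the scalar field equation
\begin{equation}\label{eq}
-\Delta u=g(u),\qquad u\in H^1(\R^N),\quad N\ge2 .
\end{equation}
We write $G(s)=\int_0^sg$ and assume the following.
\begin{itemize}
\item[(g1)] $g\in C^1(\R)$ is odd, and $g(s)=-ms+O(|s|^{1+\alpha})$ as $s\to0$ for some $m,\alpha>0$.
\item[(g2)] If $N\ge3$, then $\limsup_{s\to+\infty}g(s)s^{-\frac{N+2}{N-2}}\le0$. If $N=2$, then $\limsup_{s\to+\infty}g(s)e^{-bs^2}\le0$ for all $b>0$.
\item[(g3)] $G(\zeta)>0$ for some $\zeta>0$.
\end{itemize}
Apart from the regularity in (g1), these are the conditions under which Berestycki and Lions \cite{BL1,BL2} found a ground state and infinitely many radial solutions; see \cite{BGK} for $N=2$. Positive solutions are radial \cite{GNN}. The question whether nonradial solutions exist goes back to \cite{BL2}.

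For superlinear $g$, Bartsch and Willem \cite{BW} found nonradial solutions when $N=4$ or $N\ge6$, and Lorca and Ubilla \cite{LU} treated $N=5$. Mederski \cite{Me} and Jeanjean and Lu \cite{JL} reached general Berestycki--Lions nonlinearities when $N=4$ or $N\ge6$. For $N=5$ see the recent work of Ji and Luo \cite{JiLuo}. These variational constructions use large symmetry groups which are not available when $N=2,3$.

We turn to gluing constructions. Malchiodi \cite{Ma} showed that chains of bumps can play the role of Delaunay ends. Musso, Pacard, and Wei \cite{MPW} closed up such chains and obtained finite energy solutions with symmetry $D_k\times O(N-2)$ for all $N\ge2$. Ao, Musso, Pacard, and Wei \cite{AMPW} then used signed networks to produce solutions in $\R^2$ with no symmetry at all. Both constructions need a nondegenerate positive solution, which (g1)--(g3) are not known to provide. To our knowledge two problems have remained open. The first is whether \eqref{eq} has a solution without symmetry when $N\ge3$, even for $-\Delta u+u=u^3$ in $\R^3$. The second is whether it has any nonradial solution when $N=2,3$ if nondegeneracy is not assumed.

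In this paper we prove that \emph{under \textup{(g1)--(g3)}, for every $N\ge2$, equation \eqref{eq} has solutions of arbitrarily large energy whose symmetry group is trivial} (Theorem \ref{main}). This solves the first problem, and solves the second under (g1). We do not treat merely continuous $g$, which the variational results allow.

The plan comes from the work of Breiner and Kapouleas \cite{BK}, which builds on \cite{K1,K2}. One places building blocks along a balanced graph, imposes no symmetry, solves the equation modulo a substitute kernel, and removes that kernel by deforming the graph. We describe how each step is carried out here.

\subsection*{The graph and the parameters}
Bumps of the same sign attract and bumps of opposite sign repel. An edge of weight $\omega_e$ is therefore realized by a chain of constant or alternating sign, according to the sign of $\omega_e$. The graphs of \cite{BK} have rays, which can absorb any unbalancing. Finite energy rules out rays, and then the edge lengths $L_e$ must satisfy one relation. As in \cite{AMPW}, this relation involves the quantity $\sum\omega_eL_e\log|\omega_e|$. We construct graphs spanning $\R^N$ for which it is as large as we please compared with $\sum|\omega_e|L_e$. They consist of two concentric copies of a product of polygons, joined by spokes. For $N=2$ this is essentially the configuration of \cite{MPW}.

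\subsection*{Building blocks and the substitute kernel}
To allow degenerate ground states we give each bump an extra parameter, its height, and we add one function per bump to the substitute kernel. The enlarged linear problem is always invertible. The minimizing property of ground states forces the coefficient of the extra function to change sign as the height varies. Minimality has replaced nondegeneracy before, in the variational gluing of Byeon and Jeanjean \cite{BJ}.

\subsection*{The geometric principle}
A balancing formula expresses the rest of the substitute kernel through the forces between neighboring bumps. We cannot control the heights, so we know these forces only up to a bounded factor. Our graphs are designed to tolerate this, and a degree argument completes the construction.

\subsection*{Outline of the paper}
Section \ref{graphs} constructs the graphs and Section \ref{blocks} the building blocks. Section \ref{initial} positions the blocks. In Section \ref{linear} we solve the equation modulo the substitute kernel, and in Section \ref{geo} we prescribe that kernel. The main theorem is proved in Section \ref{mainsec}. Two technical proofs are left to the appendices.

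\subsection*{Notation and conventions}
By scaling we take $m=1$. We assume $\alpha\le1$, and set $\beta=\alpha/4$ and $h(s)=g(s)+s$. We fix $\delta>0$ with $g'\le-\frac12$ on $[-2\delta,2\delta]$.

We may assume $g(\zeta)>0$. If $g$ has a first zero $s_1>\zeta$, we replace it on $(s_1,\infty)$ by a bounded nonpositive $C^1$ continuation, keeping it odd. By the maximum principle, decaying solutions of the new equation satisfy $|u|\le s_1$ and so solve the old one. Hence we may assume that the quantities in (g2) tend to zero.

Let $K$ be the decaying fundamental solution of $-\Delta+1$, viewed also as a function of the radius. Both $K(r)$ and $-K'(r)$ are asymptotic to $c_Nr^{-(N-1)/2}e^{-r}$ as $r\to\infty$. Let $X$ be the space of $C^1$ functions that vanish at infinity together with their gradient, with the $C^1$ norm. Products of spaces carry the maximum norm.

\section{Finite Graphs}\label{graphs}

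A graph $\Gamma$ consists of finitely many vertices $P_v\in\R^N$, straight edges $e$ oriented from a vertex $e^-$ to a vertex $e^+$, and weights $\omega_e\ne0$. Given vectors $z=(z_v)$ at the vertices, we write $z_e=z_{e^+}-z_{e^-}$. In particular $P_e=L_e\nu_e$, where $L_e$ is the length of $e$ and $|\nu_e|=1$. We set
\[
(Rz)_e=\langle\nu_e,z_e\rangle,\qquad \Omega(y,z)=\sum_e\frac{\omega_e}{L_e}\langle y_e,z_e\rangle,
\]
\[
H(\Gamma)=\sum_e\omega_eL_e\log|\omega_e|,\qquad |\Gamma|=\sum_e|\omega_e|L_e .
\]
Let $\FF=\ker R$. Let $\KK\subset\FF$ be the space of infinitesimal rigid motions $z_v=AP_v+c$, with $A$ skew.

\begin{definition}
A \emph{stress} is a family $(f_e)$ with $\sum f_e(Rz)_e=0$ for all $z$. Equivalently, at each vertex the outgoing unit vectors weighted by $f$ sum to zero. We call $\Gamma$ \emph{balanced} if $\omega$ is a stress.
\end{definition}

If $\Gamma$ is balanced, then testing with $P$ and with $A^{T}y$ gives
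\begin{equation}\label{virial}
\sum_e\omega_eL_e=0,\qquad \Omega(AP+c,y)=0\quad\text{for every matrix $A$ and all $c$, $y$}.
\end{equation}

\begin{definition}
We call $\Gamma$ \emph{pre-embedded} if the following hold: edges meet only at common endpoints, and at angles at least $\arccos\frac14$; each vertex has degree at least three; the vertices affinely span $\R^N$; and $\sum P_v=0$.

A balanced graph is \emph{nondegenerate} if
\begin{enumerate}
\item every stress is a multiple of $\omega$, and
\item every $y\in\FF$ with $\Omega(y,\FF)=0$ belongs to $\KK$.
\end{enumerate}
\end{definition}

Nondegeneracy takes the place of the flexibility condition of \cite{BK}. Condition (2) is an indefinite version of prestress stability \cite{CW}. Since all spaces are finite dimensional, it implies
\begin{equation}\label{nondeg}
\dist(y,\KK)\le C\Big(|Ry|+\max_{z\in\FF,\ |z|=1}|\Omega(y,z)|\Big)\qquad\text{for all }y .
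\end{equation}

\subsection*{Examples of graphs}
Write $\R^N=E_1\oplus\dots\oplus E_n$ with $E_a=\mathbb C$, adding a summand $E_0=\R$ if $N$ is odd. For $k\ge13$ let $\varsigma=e^{2\pi i/k}$ and $\lambda=|1-\varsigma|^2<\frac14$. Let $\Pi$ be the product of the regular polygons with vertices $\varsigma^j\in E_a$ and, if $N$ is odd, the segment $[-\frac14,\frac14]\subset E_0$. We denote its vertices by $p=(p_a)$; they all have the same norm. An \emph{$a$-line} is a set of vertices obtained by fixing all components except $p_a$.

Give an edge $pq$ of $\Pi$ the coefficient $c_{pq}=1$ if it comes from a polygon, and $c_{pq}=\lambda/2$ if it comes from the segment. For vector valued functions on the vertices set
\[
Q(\vartheta)=\sum_{pq}c_{pq}|\vartheta(p)-\vartheta(q)|^2 .
\]
The eigenvalues of the associated graph Laplacian are sums of eigenvalues of the factors. So its kernel consists of the constants, its first positive eigenvalue is $\lambda$, and the corresponding eigenfunctions are the linear functions of $p$.

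Call $\vartheta$ a \emph{flex} of $\Pi$ if $\langle p-q,\vartheta(p)-\vartheta(q)\rangle=0$ on every edge. Call it \emph{tangential} if $\langle p,\vartheta(p)\rangle=0$ at every vertex. The first step of the next proof verifies, for $\Pi$, the stress--flex condition of \cite{CGTW}.

\begin{lemma}\label{flex}
A tangential flex satisfies $Q(\vartheta)\ge\lambda|\vartheta|^2$, with equality only if $\vartheta(p)=Ap$ with $A$ skew.
\end{lemma}

\begin{proof}
We first show that $\sum_p\vartheta(p)=0$. Let $\varrho_a=\langle p_a,\vartheta_a\rangle$, so that $\sum_a\varrho_a=0$. On an $a$-line with $a\ge1$, write the values of $\vartheta_a$ as $(\varrho^j+i\iota^j)\varsigma^j$ with $\varrho^j,\iota^j$ real. The flex condition reads
\[
(\varrho^{j+1}+\varrho^j)\sin\tfrac\pi k+(\iota^{j+1}-\iota^j)\cos\tfrac\pi k=0 .
\]
Summing over $j$ gives $\sum\varrho^j=0$. Multiplying by $\varsigma^j$ and summing gives $i\sum\iota^j\varsigma^j=\sum\varrho^j\varsigma^j$. Thus on each $a$-line
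\[
\sum\varrho_a=0,\qquad \sum\vartheta_a=C_a\sum\varrho_ap_a,
\]
with $C_a=2$. On a $0$-line $\vartheta_0$ is constant, and the same identities hold with $C_0=16$. Since $p_a$ is constant on $b$-lines for $b\neq a$,
\[
\sum_p\vartheta_a=-C_a\sum_{b\ne a}\sum_p\varrho_b\,p_a=0 .
\]

The inequality follows, and equality forces $\vartheta(p)=Ap$ for some matrix $A$. Let $S$ be the symmetric part of $A$. The flex condition shows that the diagonal blocks $S_{aa}$ vanish. Then $\langle p,Sp\rangle=0$ at all vertices shows that the other blocks vanish, because the products of a coordinate of $p_a$ with a coordinate of $p_b$, for $a<b$, are mutually orthogonal functions.
\end{proof}

\begin{prop}\label{graph}
For every $\Lambda>0$ there is a balanced, pre-embedded, nondegenerate graph in $\R^N$ with $|H(\Gamma)|\ge\Lambda|\Gamma|$.
\end{prop}

\begin{proof}
Let $\tau\ge2$. The vertices of $\Gamma$ are the points $p$ and $\tau p$. The edges and their weights are
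\[
[p,q]:\ \frac{c_{pq}|p-q|}{\lambda},\qquad [\tau p,\tau q]:\ -\frac{c_{pq}|p-q|}{\lambda},\qquad [p,\tau p]:\ |p| .
\]
The graph is balanced because $\sum_qc_{pq}(p-q)=\lambda p$.

Two edges of $\Pi$ meet at the angle $\pi/2$ or $\pi-2\pi/k$. An edge meets a spoke $[p,\tau p]$ at an angle whose cosine is $\pm|p-q|/(2|p|)$, which is at most $\frac14$ in absolute value. The three kinds of edges lie on $\partial\Pi$, on $\tau\partial\Pi$, and on distinct rays between the two. Every vertex has degree $N+1$. So $\Gamma$ is pre-embedded.

Let $V$ be the number of vertices of $\Pi$. It has $nV$ polygon edges, each of inner weight $\lambda^{-1/2}$. If $N$ is odd it has $V/2$ further edges, of inner weight $\frac14$. Hence
\[
|\Gamma|=2\tau V|p|^2,\qquad H(\Gamma)=-(\tau-1)V\big(n\log k+O(1)\big),
\]
where $O(1)$ depends only on $N$. We fix $k$ so large that $|H(\Gamma)|\ge\Lambda|\Gamma|$ for all $\tau\ge2$.

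Consider a stress, and write its value on $[p,q]$ as $x_{pq}c_{pq}|p-q|$. The equilibrium at $p$, in the direction of $E_a$ orthogonal to $p_a$, shows that $x$ is constant along each $a$-line. Call this value $x_a$. The edges of $\Pi$ at $p$ then contribute $-\lambda\sum_ax_ap_a$, which must be parallel to $p$. So all $x_a$ agree at $p$, and $x$ is constant by connectedness. This determines the stress on the spokes, and then on the outer copy. Condition (1) follows.

An element of $\FF$ is a pair $z=(\vartheta,\vartheta')$ of flexes of $\Pi$ such that $\vartheta'-\vartheta$ is tangential, and
\[
\Omega(z,z)=\frac{Q(\vartheta)}{\lambda}-\frac{Q(\vartheta')}{\lambda\tau}+\frac{|\vartheta-\vartheta'|^2}{\tau-1}.
\]
Let $\FF_+$ consist of the pairs $(\vartheta,\vartheta)$ with $\vartheta$ a flex of mean zero. Then $\Omega$ is positive definite on $\FF_+$. Let $\FF_-$ consist of the pairs $(0,\vartheta)$ with $\vartheta$ a tangential flex orthogonal to all $Ap$, $A$ skew. On $\FF_-$ we have
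\[
\tau\,\Omega(z,z)=\frac{\tau}{\tau-1}|\vartheta|^2-\frac{Q(\vartheta)}\lambda .
\]
By Lemma \ref{flex} this is negative definite once $\tau$ is large. We fix such a $\tau$.

Since $(\tau-1)(0,Ap)=(Ap,\tau Ap)-(Ap,Ap)$, we have $\FF=\KK+\FF_++\FF_-$. Suppose that $y=y_0+y_++y_-$, decomposed accordingly, is $\Omega$-orthogonal to $\FF$. By \eqref{virial},
\[
0=\Omega(y,y_+-y_-)=\Omega(y_+,y_+)-\Omega(y_-,y_-).
\]
Hence $y_\pm=0$, which is condition (2).
\end{proof}

\section{The Building Blocks}\label{blocks}

Define
\[
I(u)=\int\tfrac12|\nabla u|^2-G(u),\qquad \mathcal P(u)=\int\tfrac{N-2}2|\nabla u|^2-NG(u).
\]
Every solution of \eqref{eq} satisfies the Pohozaev identity $\mathcal P(u)=0$. By \cite{BL1,BGK} and \cite{JT}, the number
\begin{equation}\label{least}
I_0=\inf\{I(u):u\in H^1(\R^N)\setminus\{0\},\ \mathcal P(u)=0\}
\end{equation}
is positive and is attained by a positive radial solution. We call any positive radial solution of energy $I_0$ a \emph{ground state}. A ground state $U$ is determined by its height $U(0)$. Let $\mathcal S$ be the set of these heights. The next lemma is proved in Appendix \ref{appB}; compare \cite{BJ}.

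\begin{lemma}\label{compact}
The ground states form a compact subset of $X\cap H^1$. Each satisfies $g(U(0))>0$ and $U'(r)<0$ for $r>0$.
\end{lemma}

Fix $r_0$ such that all ground states are at most $\delta$ for $|x|\ge r_0$. Fix a smooth radial function $w\ge0$, $w\not\equiv0$, supported in $\{r_0<|x|<r_0+1\}$. The functions $w,\partial_1w,\dots,\partial_Nw$ span the \emph{substitute kernel} of one bump. For $U\in X$ define an operator on $X\times\R\times\R^N$ by
\[
\LL_U(\psi,a,b)=\Big(\psi-K*\big(h'(U)\psi+aw+b\cdot\nabla w\big),\ \psi(0),\ \nabla\psi(0)\Big).
\]
It is a compact perturbation of the identity, because $h'(U)$ vanishes at infinity.

\begin{lemma}\label{inv}
If $U$ is a ground state, then $\LL_U$ is invertible and $\int\nabla w\cdot\nabla U\ne0$.
\end{lemma}

\begin{proof}
We have $\int\nabla w\cdot\nabla U=\int wg(U)<0$. Let $(\psi,a,b)$ be in the kernel, so that
\[
-\Delta\psi-g'(U)\psi=aw+b\cdot\nabla w .
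\]
The function $\psi$ decays exponentially. Testing with $\partial_jU$ gives $b=0$.

Expand $\psi$ in spherical harmonics. The radial part $\psi_0$ has $\psi_0(0)=0$, so it vanishes for $r\le r_0$ by uniqueness for the initial value problem. For $r>r_0$ we have $\Delta\psi_0=-g'(U)\psi_0-aw$ with $-g'(U)>0$. If $a\ne0$, then $-a\psi_0$ becomes positive and keeps increasing, which contradicts decay. So $a=0$ and $\psi_0=0$.

The part of degree one equals $c\cdot\nabla U$ for some $c\in\R^N$. Since $\nabla\psi(0)=0$ and $U''(0)=-g(U(0))/N\ne0$, we get $c=0$. Finally, $-U'$ is a positive solution of the radial equation in degree one. By Sturm comparison there is no nontrivial regular decaying solution in any higher degree.
\end{proof}

\begin{prop}\label{family}
There are a compact interval $J\subset(0,\infty)$ and continuous maps $s\mapsto U_s\in X$ and $s\mapsto\phi(s)\in\R$ on $J$ with the following properties.
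\begin{enumerate}
\item $U_s$ is positive and radial, $U_s(0)=s$, $U_s\le Ce^{-|x|/2}$, and $-\Delta U_s=g(U_s)+\phi(s)w$.
\item $\LL_{U_s}$ is invertible and $\int\nabla w\cdot\nabla U_s\ne0$.
\item $\phi$ takes nonzero values of opposite signs at the endpoints of $J$.
\item With $\rho_s=h(U_s)+\phi(s)w$, the function $c(s)=\int\rho_s(x)e^{x_1}dx$ is continuous and positive.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J_0$ be a connected component of $\mathcal S$. It is a point or a compact interval. Apply the implicit function theorem along $J_0$ to the system
\[
u=K*(h(u)+aw+b\cdot\nabla w),\qquad u(0)=s,\qquad\nabla u(0)=0 .
\]
By Lemma \ref{inv} we obtain a $C^1$ curve of solutions $u=U_s$, $a=\phi(s)$, on an open interval $J_1\supset J_0$. By local uniqueness $U_s$ is radial and $b=0$, and on $J_0$ the curve consists of ground states. Shrink $J_1$ so that (2) holds, $U_s>0$ for $r\le r_0+1$, and $|U_s|\le2\delta$ for $r\ge r_0$. The maximum principle then gives (1). It also gives the exponential decay of $\partial_sU_s$, and $U_s\le C_\gamma e^{-\gamma r}$ for every $\gamma<1$.

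Thus $\rho_s=O(e^{-(1+\beta)r})$, and $U_s=K*\rho_s$ gives $U_s/K\to c(s)$ at infinity. For large $r$, $U_s$ solves the radial equation of $K$ up to an exponentially small potential. By asymptotic integration a nontrivial decaying solution is asymptotic to a nonzero multiple of $K$. This proves (4).

It remains to show that $\phi$ takes both signs on $J_1$. Suppose it does not. Then $\phi=\phi'=0$ on $J_0$. For $s\in J_0$ the function $\partial_sU_s$ therefore solves the homogeneous linearized equation, decays, and equals $1$ at the origin. It has no zero in $r\ge r_0$: by the maximum principle it would vanish beyond that zero, and hence everywhere. So after shrinking $J_1$, the integral $\int w\,\partial_sU_s$ has one sign and is bounded away from zero.

The function $\mathcal E(s)=I(U_s)$ equals $I_0$ on $J_0$ and satisfies $\mathcal E'=\phi\int w\,\partial_sU_s$. It is therefore monotone. So there is an endpoint $s_0$ of $J_0$ such that, for $s\notin J_0$ on that side,
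\begin{equation}\label{drop}
I_0-\mathcal E(s)\ge c\,\Big|\int_{s_0}^s\phi\Big|>0 .
\end{equation}
The last inequality is strict because otherwise $\mathcal S$ would contain an interval larger than $J_0$.

On the other hand, $\mathcal P(U_s)=-\phi(s)\int w\,x\cdot\nabla U_s=O(|\phi(s)|)$, and
\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\mathcal P((1+\epsilon)U_s)=-2\int|\nabla U_s|^2+O(|\phi(s)|).
\]
For $s$ near $s_0$ there is thus $\epsilon=O(|\phi(s)|)$ with $\mathcal P((1+\epsilon)U_s)=0$. Since $I'(U_s)U_s=O(|\phi(s)|)$, the definition \eqref{least} gives
\[
I_0-\mathcal E(s)\le C\phi(s)^2=2C\int_{s_0}^s\phi\phi'=o(1)\Big|\int_{s_0}^s\phi\Big|\qquad\text{as }s\to s_0 .
\]
This contradicts \eqref{drop}. We take for $J$ the interval between two points at which $\phi$ has opposite signs.
\end{proof}

We fix $C_0\ge2$ such that $2/C_0\le c(s)c(s')\le C_0/2$ for all $s,s'\in J$.

\section{Construction of the Initial Configuration}\label{initial}

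By Proposition \ref{graph}, fix a balanced, pre-embedded, nondegenerate graph with
\begin{equation}\label{gap}
|H(\Gamma)|\ge4\log C_0\,|\Gamma| .
\end{equation}
The construction involves a constant $B$, fixed in Section \ref{geo}, and a large parameter $\ell$. The constants in $C$ and $O(\cdot)$ depend only on $g$, on the choices made in Section \ref{blocks}, and on $\Gamma$. We write $O_B$ when they may also depend on $B$. In statements about the configurations of this section, $o(1)$ tends to zero as $\ell\to\infty$ with $B$ fixed, uniformly in all other parameters.

Choose pairwise distinct even integers
\[
m_e=\ell^2L_e\Big(1+\frac{\log|\omega_e|}{\ell}\Big)+O(1).
\]
Let $\mathcal Y$ be the orthogonal complement of $\KK\oplus\R P$. Note that $P\perp\KK$. Let $\mathcal D$ be the set of triples $(T,y,\eta)$ with
\[
|T-1|<\tfrac12,\qquad y\in\mathcal Y,\ |y|<B,\qquad \eta_{e,j}\in\R^N,\ |\eta_{e,j}|<B,\ \sum_{j=1}^{m_e}\eta_{e,j}=0 .
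\]
For parameters in $\overline{\mathcal D}$ set $t=T\ell$ and place the vertex $v$ at $X_v=\ell^2(tP_v+y_v)$. Join $X_{e^-}$ to $X_{e^+}$ by a chain of points whose successive differences, or \emph{bonds}, are
\[
D_{e,j}=X_e/m_e+\eta_{e,j},\qquad j=1,\dots,m_e .
\]
We denote all the resulting points by $x_i$, and write $i\sim j$ if $x_i,x_j$ are joined by a bond. Give each point a sign $\sigma_i$ as follows. The sign is $+1$ at the vertices, constant along edges with $\omega_e>0$, and alternating along edges with $\omega_e<0$. This is consistent because $m_e$ is even.

Write $y_e/L_e+\eta_{e,j}=\xi_{e,j}\nu_e+\xi^\perp_{e,j}$ with $\xi_{e,j}^\perp\perp\nu_e$.

\begin{lemma}\label{geom}
For $\ell$ large,
\begin{equation}\label{bond}
|D_{e,j}|=t-T\log|\omega_e|+\xi_{e,j}+o(1),\qquad \frac{D_{e,j}}{|D_{e,j}|}=\nu_e+\frac{\xi^\perp_{e,j}+o(1)}t .
\end{equation}
Two distinct points not joined by a bond are at distance at least $6t/5$.
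\end{lemma}

\begin{proof}
The choice of $m_e$ gives
\[
D_{e,j}=(t-T\log|\omega_e|)\nu_e+y_e/L_e+\eta_{e,j}+O_B(\ell^{-1}),
\]
which implies \eqref{bond}. In particular every bond equals $t(\nu_e+o(1))$. The last claim is then clear for points on one edge or on disjoint edges. Suppose the points lie $p\ge1$ and $q\ge1$ steps from a common vertex, along directions $\nu$ and $\nu'$. Then
\[
|p\nu-q\nu'|^2\ge p^2+q^2-\tfrac12pq\ge\tfrac38(p+q)^2,
\]
and $2\sqrt{3/8}>6/5$.
\end{proof}

Given also a height $s_i\in J$ for each point, we define the approximate solution
\begin{equation}\label{W}
W=\sum_i\sigma_iU_{s_i}(\cdot-x_i),\qquad\text{and we set}\quad w_i=w(\cdot-x_i).
\end{equation}

\section{The linearized equation}\label{linear}

In this section the $x_i$ are any finite collection of points with signs $\sigma_i$ and heights $s_i\in J$. We let $d$ be the least distance between the points, and $o(1)$ refers to $d\to\infty$. No estimate depends on the number of points. Define
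\[
\LL(\psi,a,b)=\Big(\psi-K*\Big(h'(W)\psi+\sum_i\sigma_i(a_iw_i+b_i\cdot\nabla w_i)\Big),\ \big(\psi(x_i),\nabla\psi(x_i)\big)_i\Big).
\]

\begin{prop}\label{lin}
For $d$ large, $\LL$ is invertible and $\|\LL^{-1}\|\le C$.
\end{prop}

\begin{proof}
The operator is a compact perturbation of the identity, so it suffices to prove the a priori estimate. If the estimate fails, there are configurations with $d\to\infty$ and triples $(\psi,a,b)$ of norm one whose images tend to zero.

Translate any sequence of points $x_i$ to the origin. The convolution term is bounded in $C^{1,1/2}$. So along a subsequence $s_i\to s$, and $(\sigma_i\psi(x_i+\cdot),a_i,b_i)$ converges, locally uniformly in the first entry. The limit is bounded and is annihilated by $\LL_{U_s}$. Its first entry lies in $X$, because $h'(U_s)$ vanishes at infinity. By Proposition \ref{family}(2) the limit is zero.

Hence $a,b\to0$, and $\psi\to0$ uniformly on the balls of any fixed radius about the $x_i$. Outside these balls $h'(W)$ is uniformly small if the radius is large. So $h'(W)\psi\to0$ uniformly. The equation then gives $\psi\to0$ in $X$, a contradiction.
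\end{proof}

Fix $\gamma<1$ with $(1+\alpha)\gamma\ge1+2\beta$ and $(2+\alpha)\gamma\ge2+3\beta$.

\begin{prop}\label{nonlin}
For $d$ large there are $u\in X$, $a_i\in\R$ and $b_i\in\R^N$, depending continuously on the points and the heights, such that
\begin{equation}\label{mod}
-\Delta u-g(u)=\sum_i\sigma_i(a_iw_i+b_i\cdot\nabla w_i),\qquad u(x_i)=\sigma_is_i,
\end{equation}
\begin{equation}\label{close}
\|u-W\|_X+\max_i\big(|a_i-\phi(s_i)|+|b_i|\big)=o(1),
\end{equation}
\begin{equation}\label{decay}
|u(x)|\le C\exp\big(-\gamma\min_i|x-x_i|\big).
\end{equation}
\end{prop}

\begin{proof}
We solve
\[
u=K*\Big(h(u)+\sum_i\sigma_i(a_iw_i+b_i\cdot\nabla w_i)\Big),\qquad u(x_i)=\sigma_is_i,\qquad\nabla u(x_i)=0 .
\]
The triple $(W,(\phi(s_i)),0)$ satisfies this system up to an error $o(1)$, and the linearization there is $\LL$. The function $h'$ is uniformly continuous on bounded sets. By Proposition \ref{lin}, the contraction principle applies in a ball of fixed small radius. This gives \eqref{mod}, \eqref{close} and the continuous dependence.

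Let $\gamma<\gamma_1<1$. Outside balls of a fixed large radius about the $x_i$ we have $-\Delta u+qu=0$ for a function $q\ge\gamma_1^2$. There $\sum_ie^{-\gamma_1|x-x_i|}$ is a supersolution, and the maximum principle gives \eqref{decay}.
\end{proof}

By elliptic estimates $u\in C^2$ and $\nabla u$ also decays exponentially.

\section{The Geometric Principle}\label{geo}

We apply Proposition \ref{nonlin} to the configurations of Section \ref{initial}, for which $d=t+O_B(1)$. Our aim is to choose the parameters so that all $a_i$ and $b_i$ vanish.

\subsection*{The balancing formula}
Define the \emph{unbalancing} at $x_i$ by
\[
Z_i=\sigma_i\int(a_iw_i+b_i\cdot\nabla w_i)\nabla u\ \in\R^N .
\]
It depends continuously on the parameters. By \eqref{close} and Proposition \ref{family}(2), the matrix $\sigma_i\int\nabla u\otimes\nabla w_i$ is close to a multiple of the identity that is bounded away from zero. Hence
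\begin{equation}\label{bZ}
a_i=0\quad\Longrightarrow\quad|b_i|\le C|Z_i| .
\end{equation}

\begin{lemma}\label{force}
There are $\epsilon>0$ and vectors $F_{ij}=-F_{ji}$ such that
\begin{equation}\label{sum}
Z_i=\sum_{j\sim i}F_{ij}+O_B\big(e^{-\epsilon\ell}K(t)\big).
\end{equation}
For $i\sim j$, with $D=x_j-x_i$,
\begin{equation}\label{pair}
F_{ij}=\sigma_i\sigma_jK(|D|)\Big(\kappa_{ij}\frac D{|D|}+O\big(|D|^{-1}\big)\Big),\qquad C_0^{-1}\le\kappa_{ij}\le C_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal V_i$ be the Voronoi cell of $x_i$, and set
\[
\rho_i=\mathbf 1_{\mathcal V_i}h(u)+\sigma_i(a_iw_i+b_i\cdot\nabla w_i),\qquad F_{ij}=\iint\rho_i(x)\nabla K(x-x')\rho_j(x')\,dx\,dx' .
\]
Since $\nabla K$ is odd, $F_{ij}=-F_{ji}$ and $F_{ii}=0$. From $u=\sum_jK*\rho_j$ we get
\[
\sum_{j\ne i}F_{ij}=\int\rho_i\nabla u=Z_i+\int_{\mathcal V_i}h(u)\nabla u .
\]
The last integrand is the gradient of $\int_0^uh=O(|u|^{2+\alpha})$. The cell is convex, and its boundary is at distance at least $d/2$ from $x_i$. By the divergence theorem and \eqref{decay}, the last integral is $O(e^{-(1+\beta)d})$.

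By \eqref{decay} we have $|\rho_i|\le Ce^{-(1+2\beta)|x-x_i|}$. By \eqref{close}, $\sigma_i\rho_i(x_i+\cdot)-\rho_{s_i}\to0$ locally uniformly. Lemma \ref{interaction} now gives \eqref{pair} for all $i\ne j$, with $\kappa_{ij}=c(s_i)c(s_j)+o(1)$. By Lemma \ref{geom}, the terms with $j\not\sim i$ add up to $O(e^{-11t/10})$.
\end{proof}

\subsection*{Prescribing the substitute kernel}
We compare $Z_i$ with the model unbalancing
\[
Z_i^*=\sum_{j\sim i}\sigma_i\sigma_jK(|x_j-x_i|)\frac{x_j-x_i}{|x_j-x_i|},
\]
and set $Z^\theta=(1-\theta)Z+\theta Z^*$ for $\theta\in[0,1]$. Each $Z^\theta$ satisfies the conclusions of Lemma \ref{force}, with the same constants. We consider the system
\begin{equation}\label{system}
Z_i^\theta=0\ \text{ at the interior points of the chains},\qquad (Z^\theta_v)_v\in\KK\ \text{ at the vertices}.
\end{equation}

\begin{lemma}\label{apriori}
There is a constant $C_1$, independent of $B$, with the following property. If $\ell$ is large in terms of $B$, then every solution of \eqref{system} with $(T,y,\eta)\in\overline{\mathcal D}$, $s_i\in J$ and $\theta\in[0,1]$ satisfies
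\[
|T-1|\le\tfrac13,\qquad |y|\le C_1,\qquad|\eta_{e,j}|\le C_1 .
\]
\end{lemma}

\begin{proof}
Let $K(t)\Phi_{e,j}$ be the force \eqref{pair} associated with $Z^\theta$ and the bond $D_{e,j}$. By \eqref{bond},
\begin{equation}\label{Phi}
\Phi_{e,j}=f_{e,j}\Big(\nu_e+\frac{\xi^\perp_{e,j}+O(1)}t\Big),\qquad \log|f_{e,j}|=T\log|\omega_e|-\xi_{e,j}+k_{e,j}.
\end{equation}
Here the $O(1)$ term is orthogonal to $\nu_e$, $f_{e,j}$ has the sign of $\omega_e$, and $|k_{e,j}|\le\log C_0+o(1)$. In particular $\log|f_{e,j}|=O_B(1)$.

By \eqref{sum} and $m_e=O(\ell^2)$, the first part of \eqref{system} shows that $\Phi_{e,j}$ differs from $\Phi_e:=\Phi_{e,1}$ by an exponentially small amount. So by \eqref{Phi}, $\xi_{e,j}$ and $\xi^\perp_{e,j}$ vary by $O(1)$ along each chain. Since $\sum_j\eta_{e,j}=0$, we get $\eta_{e,j}=O(1)$. Put $f_e=f_{e,1}$, and let $y_e^\perp$ be the part of $y_e$ orthogonal to $\nu_e$. Averaging \eqref{Phi} over $j$ gives
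\begin{equation}\label{avg}
\Phi_e=f_e\Big(\nu_e+\frac{y_e^\perp/L_e+O(1)}t\Big),\qquad \frac{(Ry)_e}{L_e}=T\log|\omega_e|-\log|f_e|+k_e,
\end{equation}
with $|k_e|\le\log C_0+o(1)$.

The second part of \eqref{system} says that
\begin{equation}\label{vertex}
\sum_e\langle\Phi_e,z_e\rangle=o(\ell^{-1})|z|\qquad\text{for all }z\perp\KK .
\end{equation}
Thus $\sum f_e(Rz)_e=o(1)|z|$ for all $z$. Since stresses are multiples of $\omega$, we get $f=\mu\omega+o(1)$, where $\mu>0$ and $\log\mu=O_B(1)$. Now take $z\in\FF$ in \eqref{vertex} and multiply by $t/\mu$. As $z_e\perp\nu_e$, we obtain $\Omega(y,z)=O(|z|)$. By \eqref{virial} this extends to all $z\in\FF$.

Set $y'=y+(\log\mu)P$. Then \eqref{avg} becomes
\[
(Ry')_e=L_e\big((T-1)\log|\omega_e|+k_e+o(1)\big).
\]
Multiply by $\omega_e$ and sum over $e$. The left side gives zero because $\Gamma$ is balanced. Hence
\[
|T-1|\,|H(\Gamma)|\le(\log C_0+o(1))|\Gamma|,
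\]
and \eqref{gap} gives $|T-1|\le\frac14+o(1)$. Finally $Ry'=O(1)$, and $\Omega(y',z)=\Omega(y,z)=O(|z|)$ for $z\in\FF$. So \eqref{nondeg} gives $|y|\le\dist(y',\KK)=O(1)$.
\end{proof}

We now fix $B=C_1+1$.

\begin{prop}\label{degree}
For $\ell$ large there are parameters for which all $a_i$ vanish and \eqref{system} holds with $\theta=0$.
\end{prop}

\begin{proof}
Let $\mathcal Z=\KK^\perp$, so that $\dim\mathcal Z=1+\dim\mathcal Y$. On $\overline{\mathcal D}\times\prod_iJ$ consider the map whose components are the $Z^\theta_i$ at the interior points, the projection of $(Z_v^\theta)$ to $\mathcal Z$, and the numbers $(1-\theta)a_i+\theta\phi(s_i)$. Its domain and target have the same dimension. It has no zero on the boundary, by Lemma \ref{apriori}, \eqref{close} and Proposition \ref{family}(3). So it suffices to show that its Brouwer degree is nonzero when $\theta=1$.

For $\theta=1$ the heights decouple from the other variables, and each contributes a factor $\pm1$. The map $D\mapsto K(|D|)D/|D|$ is injective with invertible derivative. So for each $(T,y)$ the interior equations have the single solution $\eta=0$, and it is nondegenerate. We may therefore deform $\eta$ to $0$ in the vertex equations, and $(T,y)$ to $(1,0)$ in the interior equations, without changing the zero set. Up to sign, the degree is that of the vertex equations at $\eta=0$, as a function of $(T,y)$.

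Divide these equations by $K(t)$, and view them as the functional $z\mapsto\sum\langle\Phi_e,z_e\rangle$ on $\mathcal Z=\FF^\perp\oplus(\FF\cap\mathcal Z)$. Multiply the second component by $t$. By \eqref{bond}, as $\ell\to\infty$ the two components converge uniformly to
\[
z\mapsto\sum_ef_e(Rz)_e\quad\text{on }\FF^\perp,\qquad z\mapsto\sum_e\frac{f_e}{L_e}\langle y_e,z_e\rangle\quad\text{on }\FF\cap\mathcal Z,
\]
where $f_e=\omega_e|\omega_e|^{T-1}\exp(-(Ry)_e/L_e)$.

This limit vanishes at $(T,y)=(1,0)$. At any zero, $f$ is a stress, so $f=\mu\omega$ with $\mu>0$. Then $y'=y+(\log\mu)P$ satisfies
\begin{equation}\label{limit}
(Ry')_e=(T-1)L_e\log|\omega_e|,\qquad\Omega(y',\FF)=0 .
\end{equation}
Pairing with $\omega$ gives $(T-1)H(\Gamma)=0$, so $T=1$. Nondegeneracy then gives $y'\in\KK$, so $y=0$. An element $(\dot T,\dot y)$ of the kernel of the derivative at $(1,0)$ satisfies \eqref{limit} with $\dot T$ in place of $T-1$ and $\dot y+\dot\mu P$ in place of $y'$, for some $\dot\mu\in\R$. It vanishes for the same reason. The limit thus has exactly one zero, which is nondegenerate, and the degree is $\pm1$ for large $\ell$.
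\end{proof}

\section{The Main Theorem}\label{mainsec}

\begin{theorem}\label{main}
Let $N\ge2$ and let $g$ satisfy \textup{(g1)--(g3)}. For every sufficiently large $\ell$, equation \eqref{eq} has a classical, exponentially decaying, sign-changing solution $u_\ell$ such that the identity is the only isometry $\Psi$ of $\R^N$ with $|u_\ell|\circ\Psi=|u_\ell|$. Moreover $I(u_\ell)\to\infty$ as $\ell\to\infty$. In particular there are infinitely many pairwise noncongruent solutions with trivial symmetry group.
\end{theorem}

\begin{proof}
Take the parameters of Proposition \ref{degree} and the function $u$ of Proposition \ref{nonlin}. By \eqref{bZ}, $b_i=0$ at the interior points of the chains. Hence
\[
-\Delta u-g(u)=\sum_vb_v\cdot\nabla w_v,\qquad Z_v=AP_v+c,\qquad|b_v|\le C|Z_v|,
\]
for some skew matrix $A$ and some vector $c$. As the $P_v$ affinely span $\R^N$, we have $|A|\le C\max|Z_v|$.

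Multiply the equation by $Y\cdot\nabla u$, where $Y(x)=Ax/(\ell^2t)+c$, and integrate. The left side gives zero because $Y$ is a Killing field. On the support of $w_v$ we have $Y=Z_v+O(|A|/\ell)$. Therefore
\[
0=\sum_v|Z_v|^2+O(\ell^{-1})\sum_v|Z_v|^2 .
\]
For large $\ell$ all $Z_v$ vanish, hence so do all $b_v$, and $u_\ell=u$ solves \eqref{eq}. It changes sign because some weights are negative. By the Pohozaev identity, $I(u)=\frac1N\int|\nabla u|^2$. By \eqref{close} this is at least a fixed positive multiple of the number of bumps, so it tends to infinity.

Let $\Psi$ be an isometry preserving $|u|$. The set $\{|u|\ge\min J\}$ contains every $x_i$, and by \eqref{decay} it lies within a bounded distance of these points. So there is a permutation $\pi$ with $|\Psi(x_i)-x_{\pi(i)}|\le C$. By Lemma \ref{geom}, $\pi$ preserves the relation $\sim$. The vertices are exactly the points with at least three neighbors, so $\pi$ permutes the chains. The $m_e$ are distinct, so $\pi$ preserves each chain and hence fixes each vertex. Thus $|\Psi(X_v)-X_v|\le C$ for all $v$.

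Since $X_v=\ell^2t(P_v+o(1))$ and the $P_v$ affinely span $\R^N$, the linear part of $\Psi$ is within $o(1)$ of the identity. The same holds, with the same bound, for every power of $\Psi$. An orthogonal map all of whose powers are within distance $1$ of the identity is the identity. So $\Psi$ is a translation, and it is trivial because $u\not\equiv0$ decays at infinity.
\end{proof}

\appendix

\section{Interaction estimates}

\begin{lemma}\label{interaction}
Suppose $|\rho|,|\rho'|\le Ce^{-(1+2\beta)|x|}$, $|\nu|=1$, and $r$ is large. Then
\[
\iint\rho(x)\,\nabla K(x-x'-r\nu)\,\rho'(x')\,dx\,dx'=K(r)\big(\kappa\nu+O(r^{-1})\big),
\]
where $\kappa=\int\rho\,e^{\nu\cdot x}\int\rho'e^{-\nu\cdot x}+o(1)$ as $r\to\infty$. The estimates depend only on $N$, $\beta$ and $C$.
\end{lemma}

\begin{proof}
The integral equals $\int\Theta(z)\nabla K(z-r\nu)\,dz$, where $\Theta(z)=\int\rho(x'+z)\rho'(x')\,dx'$ satisfies $|\Theta(z)|\le Ce^{-(1+\beta)|z|}$.

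We have $e^{-|z|}\le e^{-r}e^{|z-r\nu|}$. Also $|\nabla K(x)|e^{|x|}$ is locally integrable and bounded at infinity. So the region $|z|>r/2$ contributes $O(e^{-(1+\beta/4)r})$.

For $|z|\le r/2$ we have $|\nabla K(z-r\nu)|\le CK(r)e^{|z|}$. The component orthogonal to $\nu$ gains a factor $2|z|/r$, and so contributes $O(K(r)/r)$. The $\nu$-component, divided by $K(r)$, tends to $e^{\nu\cdot z}$ locally uniformly. Dominated convergence gives the value of $\kappa$.
\end{proof}

\section{Compactness of the ground states}\label{appB}

\begin{proof}[Proof of Lemma \ref{compact}]
Let $U$ be a ground state. The Pohozaev identity gives $\int|\nabla U|^2=NI_0$. The function $\frac12U'^2+G(U)$ decreases strictly to zero. So if $U'(r_1)=0$, then $U$ never returns to the value $U(r_1)$, and must stay below it. Moreover $g(U(r_1))\ne0$, by uniqueness for the ODE. Every critical point is thus a nondegenerate local maximum. It follows that $U'<0$ on $(0,\infty)$ and $g(U(0))>0$. In particular $U(0)>\delta$.

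Define $r_U$ by $U(r_U)=\delta$. For $r\ge r_U$ we have $U'^2\ge-2G(U)\ge U^2/2$. This gives $U\le\delta e^{-(r-r_U)/\sqrt2}$. It also gives $\int|\nabla U|^2\ge c\,\delta^2r_U^{N-1}$, so $r_U$ is bounded.

Let $s=U(0)$ and $M=\max_{[0,s]}g$. The equation gives $U(r)\ge s-Mr^2/(2N)$, so $U\ge s/2$ for $r\le r_s:=(Ns/M)^{1/2}$. If $N\ge3$, the Sobolev inequality bounds $s^{2N/(N-2)}r_s^N$, whence $M\ge cs^{(N+2)/(N-2)}$. If $N=2$ and $s>4\delta$, the capacity of an annulus gives
\[
2I_0\ge\frac{2\pi(s/4)^2}{\log(r_U/r_s)},
\]
whence $\log M\ge cs^2-C$. In both cases (g2) bounds $s$.

The ground states are therefore uniformly bounded and decay uniformly exponentially. By elliptic estimates, every sequence of them has a subsequence converging in $X\cap H^1$. The limit is a nonnegative radial solution of energy $I_0>0$, and so is a ground state.
\end{proof}

\end{document}
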